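\documentclass[reqno,11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Lem}[Thm]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\newcommand{\R}{\mathbb{R}}
\renewcommand{\S}{\mathbb{S}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\tf}{t_{\mathbf f}}
\newcommand{\xb}{x_{\mathbf b}}
\allowdisplaybreaks

\begin{document}

\title[Stationary Boltzmann equation with large data]{Stationary Solutions with Large Boundary Data for the Boltzmann Equation in Bounded Domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In domains without symmetry, stationary solutions of the Boltzmann equation have been constructed in perturbative regimes, or after deleting all collisions that involve a slow particle. We remove both restrictions. For every cutoff potential, hard or soft, and every inflow with finite flux of mass, energy and entropy, we construct a stationary renormalized solution in a bounded Lipschitz domain of $\R^3$. The boundary may reflect diffusely, at an arbitrary nonconstant temperature, any fraction of the particles that stays below one. It may reflect all of them on a convex obstacle. The solution has finite energy and finite entropy production. Its density is finite almost everywhere, but we do not prove that the total mass is finite. The proof rests on a pointwise estimate: at high density, the renormalized loss term is negligible compared with the sum of the energy, the entropy production and the square root of the determinant of the momentum flux. The last quantity is controlled by Serre's compensated integrability.
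\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Boltzmann equation}
The steady states of a dilute gas in a region $\Omega\subset\R^3$ are the nonnegative solutions $F=F(x,v)$ of
\begin{equation}\label{BE}
v\cdot\nabla_xF=Q(F,F),\qquad (x,v)\in\Omega\times\R^3 .
\end{equation}
The collision operator $Q=Q^+-Q^-$ acts on the velocity only:
\[
Q^+(f,g)(v)=\int_{\R^3}\int_{\S^2}B\,f(v')g(u')\,d\omega du,\qquad
Q^-(f,f)=\nu_ff,\qquad \nu_f(v)=\int_{\R^3}\int_{\S^2}B\,f(u)\,d\omega du,
\]
where
\[
v'=\frac{v+u}2+\frac{|v-u|}2\omega,\qquad u'=\frac{v+u}2-\frac{|v-u|}2\omega .
\]
Let $\theta\in[0,\pi]$ be the angle between $v-u$ and $\omega$. We assume
\begin{equation}\label{kernel}
B=|v-u|^\gamma b(\cos\theta),\qquad -3<\gamma\le1,\qquad b\ge0,\qquad 0<\|b\|:=\int_{\S^2}b\,d\omega<\infty .
\end{equation}
This covers hard spheres and all hard and soft potentials with angular cutoff. Since $\|b\|$ is arbitrary, so is the Knudsen number. We write $\mu(v)=(2\pi)^{-3/2}e^{-|v|^2/2}$.

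\subsection{Domain and boundary condition}
The domain $\Omega$ is bounded and Lipschitz, with outer normal $n(x)$. We set
\[
\gamma_\pm=\{(x,v)\in\partial\Omega\times\R^3:\pm n(x)\cdot v>0\},\qquad d\xi=|n(x)\cdot v|\,dS(x)dv .
\]
The wall temperature $T_w$ is a measurable function on $\partial\Omega$ with $0<\inf T_w\le\sup T_w<\infty$. The wall Maxwellian is
\[
M_x(v)=\frac1{2\pi T_w(x)^2}\,e^{-\frac{|v|^2}{2T_w(x)}},
\]
so that $d\sigma_x=M_x(v)|n(x)\cdot v|\,dv$ is a probability measure on each half-space $\{\pm n(x)\cdot v>0\}$. Given an inflow $G$ on $\gamma_-$ and a measurable $\alpha:\partial\Omega\to[0,1]$, we impose
\begin{equation}\label{BC}
F|_{\gamma_-}=(1-\alpha)G+\alpha M_x\,j_F,\qquad j_F(x)=\int_{n(x)\cdot v>0}F(x,v)\,\{n(x)\cdot v\}\,dv .
\end{equation}
Our hypotheses contain no smallness condition:
\begin{itemize}
\item[(H1)] $G\ge0$ and $\int_{\gamma_-}G\,(1+|v|^2+\log^+G)\,d\xi<\infty$.
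\item[(H2)] $\partial\Omega=\Gamma_o\cup\Gamma_w$, where $\sup_{\Gamma_o}\alpha<1$ and $\alpha=1$ on $\Gamma_w$. There is $\phi\in C^2(\overline\Omega)$ with $\nabla^2\phi\ge0$ in $\Omega$ and $\nabla\phi=-n$ a.e.\ on $\Gamma_w$.
\end{itemize}
If $\Gamma_w=\emptyset$ we take $\phi=0$, and $\Omega$ is arbitrary. This includes the inflow problem $\alpha\equiv0$. The main example with $\Gamma_w\ne\emptyset$ is a wind tunnel $\Omega=\mathcal O\setminus K$, where $K\subset\mathcal O$ is a compact convex body of class $C^2$ and $\phi=\operatorname{dist}(\cdot,K)$. The body reflects diffusely, and a stream of any Mach number enters through $\partial\mathcal O$.

\subsection{Characteristics}
For $z=(x,v)\in\gamma_-$, let $\tf(z)=\sup\{t\ge0:x+sv\in\Omega\text{ for }0<s<t\}$. We call $\{(x+sv,v):0\le s\le\tf\}$ the \emph{chord} of $z$. By the area formula,
\begin{equation}\label{chord}
\int_{\Omega\times\R^3}g\,dxdv=\int_{\gamma_-}\int_0^{\tf}g(x+sv,v)\,ds\,d\xi ,
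\end{equation}
and $(x,v)\mapsto(x+\tf v,v)$ is, up to null sets, a $d\xi$-preserving bijection from $\gamma_-$ to $\gamma_+$. Its inverse is written $(x,v)\mapsto(\xb(x,v),v)$. If $g$ and $v\cdot\nabla_xg$ are integrable, then $g$ is absolutely continuous on almost every chord. Its traces are its values at the endpoints.

\subsection{Notations}
\begin{enumerate}
\item For $f=f(v)\ge0$, the density, the energy and the momentum flux are
\[
\rho(f)=\int f\,dv,\qquad E(f)=\int|v|^2f\,dv,\qquad P(f)=\int v\otimes v\,f\,dv .
\]
We put $\Delta(f)=(\det P(f))^{1/2}$, which is nondecreasing in $f$.
\item $\Psi(X,Y)=(X-Y)\log(X/Y)$ is extended to $[0,\infty)^2$ by lower semicontinuity. The entropy production is
\[
D(f)=\frac14\iiint B\,\Psi\big(f(v)f(u),f(v')f(u')\big)\,d\omega dudv .
\]
\item $h(s)=s\log s-s+1$, $\langle v\rangle=(1+|v|^2)^{1/2}$ and $\bar\gamma=\max\{\gamma,0\}$.
\item For $R\ge2$, we set $V_R=\{|v|\le R\}$ if $\gamma\ge0$, and $V_R=\{1/R\le|v|\le R\}$ if $\gamma<0$.
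\item An equi-integrable family is always understood to be bounded in $L^1$.
\end{enumerate}

\subsection{Renormalized solutions}
We use the renormalization of DiPerna and Lions \cite{DL}.

\begin{Def}\label{def}
A measurable $F\ge0$ is a \emph{renormalized solution} of \eqref{BE}, \eqref{BC} if:
\begin{enumerate}
\item $|v|^2F\in L^1(\Omega\times\R^3)$, and $F(x,\cdot)\in L^1(\R^3)$ for a.e.\ $x$;
\item for every $R\ge2$, both $Q^+(F,F)/(1+F)$ and $Q^-(F,F)/(1+F)$ belong to $L^1(\Omega\times V_R)$, and
\[
v\cdot\nabla_x\log(1+F)=\frac{Q(F,F)}{1+F}
\]
holds there in the sense of distributions;
\item $j_F\in L^1(\partial\Omega)$, and \eqref{BC} holds a.e.\ on $\gamma_-$.
\end{enumerate}
\end{Def}

Such an $F$ is bounded on almost every chord. Hence $Q^\pm(F,F)$ are integrable on almost every chord, and the equation holds there without renormalization:
\[
F(x+sv,v)=F(x,v)+\int_0^sQ(F,F)(x+rv,v)\,dr,\qquad 0\le s\le\tf(x,v).
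\]

\subsection{Main results}
The first theorem is a functional inequality in the velocity variable. It takes the place of the bounds on mass and entropy, which the stationary problem does not provide.

\begin{Thm}[Pointwise estimate for the loss term]\label{thm1}
Assume \eqref{kernel}. For every $R\ge2$ and $\eps>0$ there is $\rho_0=\rho_0(R,\eps,B)$ such that every $f\ge0$ with $E(f)<\infty$ and $\rho_0\le\rho(f)<\infty$ satisfies
\[
\int_{V_R}\frac{Q^-(f,f)}{1+f}\,dv\le\eps\,\big(1+E(f)+\Delta(f)+D(f)\big).
\]
\end{Thm}

\begin{remark}
The term $\Delta(f)$ cannot be omitted. For $f=\rho\mu$ with $\rho$ large, the left side and $E(f)$ are of order $\rho$, and $D(f)=0$.
\end{remark}

The main result is the following.

\begin{Thm}[Large data problem]\label{thm2}
Let $\Omega\subset\R^3$ be a bounded Lipschitz domain, and assume \eqref{kernel}, {\rm(H1)} and {\rm(H2)}. Then \eqref{BE}, \eqref{BC} has a renormalized solution $F$ such that
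\begin{equation}\label{bounds}
\int_\Omega\big(E(F)+\Delta(F)+D(F)\big)\,dx+\int_{\gamma_+\cup\gamma_-}(1+|v|^2)F\,d\xi<\infty .
\end{equation}
The outgoing and incoming fluxes of mass are equal:
\begin{equation}\label{mass}
\int_{\gamma_+}F\,d\xi=\int_{\gamma_-}F\,d\xi .
\end{equation}
If $T_w\equiv1$, then in addition
\begin{equation}\label{entropy}
\int_\Omega D(F)\,dx\le\int_{\gamma_-}(1-\alpha)\,h(G/\mu)\,\mu\,d\xi .
\end{equation}
\end{Thm}

\begin{remark}
We do not prove that $\rho(F)\in L^1(\Omega)$. The integrability of $Q^-/(1+F)$ and of $|v|^2F$ does give finite mass on each set $\{x:\int_{V_R}\min\{F,1\}\,dv\ge\delta\}$, $\delta>0$. An infinite mass could therefore consist only of slow particles, in places that fast particles hardly reach. Uniqueness is not claimed.
\end{remark}

\begin{remark}
The closed vessel, $\alpha\equiv1$, is not covered. In that case $F=0$ is a solution and one must prescribe, say, $\int j_F\,dS$. Our estimates do not prevent this normalization from being lost by concentration on the wall.
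\end{remark}

For the evolution problem with an isothermal diffuse wall, much is known. Guo \cite{Guo} proved exponential convergence to $\mu$ for small bounded perturbations, and Duan--Wang \cite{DW} allowed large amplitudes. Deng--Kim--Lee \cite{DKL} treated large data in $L^p_vL^\infty_x$ with small relative entropy, by means of a pointwise estimate for the gain term. See \cite{HJKLP,Lee} for recent work on large solutions. For data of arbitrary size, renormalized solutions were constructed by DiPerna--Lions \cite{DL}, and in domains by Hamdache \cite{Ham} and Mischler \cite{Mis}. On the torus they are now known to be nonunique \cite{OAI}. The relaxation theorems of \cite{Guo,DW,DKL} rely on the boundary being in equilibrium with $\mu$. When the boundary is far from equilibrium, the first question is whether there is a steady state at all.

Stationary solutions near a Maxwellian were constructed by Guiraud \cite{Gui} and Esposito--Guo--Kim--Marra \cite{EGKM}, and for slow flow past a body by Ukai--Asano \cite{UA}. We refer to \cite{Mas} for large Knudsen numbers and to \cite{CZ,Med} for recent work on nonisothermal walls. For large data and one space variable, Arkeryd--Cercignani--Illner \cite{ACI} obtained measure solutions in a slab. Arkeryd--Nouri obtained $L^1$ solutions in a slab \cite{AN98,AN00} and between coaxial cylinders \cite{AN05}.

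The closest result to ours is that of Arkeryd--Nouri \cite{AN02}. They solve the inflow problem with large data in several space variables, for a kernel truncated so that slow particles do not collide. Their solutions belong to $L^1$, but they solve a modified equation. To our knowledge, Theorem \ref{thm2} is the first existence theorem for large data and the unmodified equation in a domain without symmetry.

We now describe the proof. The conservation laws and the $H$-theorem bound $\int E\,dx$ and $\int D\,dx$. They bound neither the mass nor the entropy, because a cold Maxwellian at rest has $D=0$ and can carry any mass with little energy. We do not try to exclude the formation of such cold gas in the approximate solutions. We show that it leaves no defect in the renormalized equation.

The momentum flux $P(F)$ is a nonnegative divergence-free tensor, so Serre's inequality \cite{Serre} bounds $\int\Delta\,dx$. Suppose that at some point $\rho$ is large and $E+\Delta+D=O(\rho)$. The bound on $\Delta$ concentrates the velocities near a plane. Collisions would scatter particles out of this plane, so the bound on $D$ concentrates them near a single velocity. Collisions of the remaining particles with this core are then irreversible, and each of them produces entropy of order $\log\rho$. This gives Theorem \ref{thm1}, and with it the weak compactness of the renormalized collision terms.

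In the limit, $\Omega$ splits into two sets. On the first, the entropy production makes the velocity distributions weakly compact. On the second, the approximate solutions tend to zero almost everywhere, whatever mass they carry near $v=0$, and the limit is vacuum. We join the two sets along characteristics.

The idea of using entropy production in place of entropy is due to Arkeryd and Nouri \cite{AN98,AN02}. Serre \cite{Serre} applied his inequality to the evolution Boltzmann equation. We also use the compactness of the gain term, due to Lions \cite{Lions}. At the wall we follow Mischler \cite{Mis} in using the Darroz\`es--Guiraud information. The new ingredients are Theorem \ref{thm1} and the passage to the limit without a bound on the mass.

\subsection{Organization of the paper}
Section \ref{sec2} collects known results and elementary tools. Section \ref{sec3} proves Theorem \ref{thm1} and a compactness lemma in velocity. Section \ref{sec4} constructs approximate solutions and derives their uniform bounds. Section \ref{sec5} proves Theorem \ref{thm2}.

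\section{Preliminaries}\label{sec2}

\subsection{Compensated integrability and compactness}

\begin{Lem}[Serre \cite{Serre}]\label{serre}
Let $A$ be an integrable, compactly supported field of symmetric nonnegative $3\times3$ matrices on $\R^3$. If its row-wise divergence is a finite measure, then
\[
\int_{\R^3}(\det A)^{1/2}\,dx\le C\,\|\operatorname{Div}A\|_{\mathcal M}^{3/2},
\]
where $C$ is an absolute constant.
\end{Lem}

\begin{Lem}[Velocity averaging \cite{GLPS}]\label{avg}
Let $V\subset\R^3$ be compact. If $(g_k)$ and $(v\cdot\nabla_xg_k)$ are equi-integrable on $\Omega\times V$, then $(\int_Vg_k\psi\,dv)$ is relatively compact in $L^1(\Omega)$ for every $\psi\in L^\infty(V)$.
\end{Lem}

We call a kernel $\tilde B$ \emph{regular} if it is a smooth, compactly supported function of $(|v-u|,\theta)\in(0,\infty)\times(0,\pi)$.

\begin{Lem}[Lions \cite{Lions}]\label{lions}
The gain term $\tilde Q^+$ of a regular kernel satisfies
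\[
\|\tilde Q^+(f,g)\|_{H^1(\R^3)}\le C\|f\|_{L^1}\|g\|_{L^2}.
\]
\end{Lem}

The next lemma allows us to argue at one point, or on one chord, at a time.

\begin{Lem}\label{select}
On a finite measure space, let $S_k\ge0$ be bounded in $L^1$ and let $Z_k\ge0$ be measurable. Suppose that, for a.e.\ $y$, $Z_k(y)\to0$ along every subsequence on which $S_k(y)$ is bounded. Then $Z_k\to0$ in measure.
\end{Lem}

\begin{proof}
For each $K$ we have $Z_k\1_{\{S_k\le K\}}\to0$ a.e., and $\{S_k>K\}$ has measure at most $C/K$.
\end{proof}

\subsection{Truncated kernels and entropy production}
For integers $k\ge2$, put
\[
b_k=\min\{b,k\}\,\1_{\{1/k\le\theta\le\pi-1/k\}},\qquad
B_k=|v-u|^\gamma\,b_k\,\1_{\{|v-u|\ge1/k,\ |v|^2+|u|^2\le k^2\}},
\]
and let $B_\infty=B$. The objects built from $B_k$ are denoted by $Q_k^\pm$, $\nu_{k,f}$ and $D_k$. The kernel $B_k$ has the usual collision symmetries. Thus $Q_k$ conserves mass, momentum and energy, and $-\int Q_k(f,f)\log f\,dv=D_k(f)$. We fix $k_0$ such that $b_*:=b_{k_0}$ has positive integral, and we consider only $k\ge k_0$.

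For $X,Y\ge0$ and $L\ge2$,
\begin{equation}\label{XY}
X\le LY+\frac2{\log L}\Psi(X,Y),
\end{equation}
because $X>LY$ implies $X-Y\ge X/2$. In particular,
\begin{equation}\label{gainloss}
Q_k^+(f,f)\le L\,Q_k^-(f,f)+\frac2{\log L}\,d_k(f),
\end{equation}
where $d_k(f)=\iint B_k\Psi\,d\omega du$ has integral $4D_k(f)$.

\begin{Lem}\label{transfer}
Let $k_0\le k\le\infty$, $0\le p\in L^1(\R^3)$, $A\subset\R^3$, and $\Phi=\Phi(|v-u|)\ge0$. Let $\mathcal A$ be a set of triples $(v,u,\omega)$ on which
\[
|v-u|\ge1/k,\qquad|v|^2+|u|^2\le k^2,\qquad\Phi\le K|v-u|^\gamma,\qquad v',u'\in A .
\]
Then, for $L\ge2$,
\[
\int_{\mathcal A}\Phi\,b_*\,p(v)p(u)\,d\omega dudv\le\frac{8K}{\log L}D_k(p)+L\|b\|\iint_{A\times A}\Phi\,p(v)p(u)\,dudv .
\]
\end{Lem}

\begin{proof}
Apply \eqref{XY} with $X=p(v)p(u)$ and $Y=p(v')p(u')$. For the term containing $\Psi$, use $\Phi b_*\le KB_k$ on $\mathcal A$. For the other term, use the pre-postcollisional change of variables, which preserves $\Phi b_*\,d\omega dudv$.
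\end{proof}

\section{Pointwise estimates for the collision operator}\label{sec3}

\subsection{The loss term at high density}
Theorem \ref{thm1} is the case $k=\infty$ of the following lemma.

\begin{Lem}\label{key}
For $R\ge2$ and $\eps>0$ there is $\rho_0=\rho_0(R,\eps,B)\ge k_0$ with the following property. If $f\ge0$, $E(f)<\infty$, $\rho_0\le\rho(f)<\infty$ and $\rho(f)\le k\le\infty$, then
\begin{equation}\label{keyineq}
\int_{V_R}\frac{Q^-(f,f)}{1+f}\,dv\le\eps\,\big(1+E(f)+\Delta(f)+D_k(f)\big).
\end{equation}
\end{Lem}

\begin{proof}
Write $\rho=\rho(f)$, $E=E(f)$ and $S=E+\Delta(f)+D_k(f)$. It suffices to prove, for every $\eps>0$ and all sufficiently large $\rho$, that
\begin{equation}\label{Jgoal}
J:=\int_{|v|\le R}\int_{\R^3}\min\{f(v),1\}\,f(u)\,|v-u|^{\bar\gamma}\,dudv\le\eps(1+S).
\end{equation}
This is clear if $\gamma\ge0$. If $\gamma<0$, let $\delta\le1/(2R)$. The pairs with $v\in V_R$ and $|v-u|\le\delta$ have $|u|\ge1/(2R)$. So the left side of \eqref{keyineq} is at most $C_R\delta^{3+\gamma}E+\|b\|\delta^\gamma J$, and we choose $\delta$ first.

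We always have $J\le C_R(\rho+\sqrt{\rho E})\le\frac\eps2E+C_{R,\eps}\rho$. Hence \eqref{Jgoal} holds if $S\ge\Lambda\rho$, where $\Lambda=2C_{R,\eps}/\eps$. From now on we assume $S\le\Lambda\rho$. Implied constants depend only on $R,\eps,B$, and $\rho$ is large in terms of these. The probability density $p=f/\rho$ satisfies
\begin{equation}\label{pbounds}
E(p)\le\Lambda,\qquad\det P(p)\le\Lambda^2/\rho,\qquad D_k(p)=\rho^{-2}D_k(f)\le\Lambda/\rho .
\end{equation}
We also write $p\{\cdots\}$ for the probability of a set.

\smallskip\noindent\textbf{Step 1: Concentration near a plane.}
Let $\lambda$ be the smallest eigenvalue of $P(p)$, with unit eigenvector $e$. Then $\lambda\le E/\rho$ and $\lambda\lesssim\rho^{-1/3}$. Put $w=\max\{\lambda^{2/5},\rho^{-1/2}\}$. Then $w\lesssim\rho^{-2/15}$ and
\begin{equation}\label{wcube}
\rho w^3\le\lambda^{1/5}E+\rho^{-1/2}\lesssim\rho^{-1/15}(1+E).
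\end{equation}
By Chebyshev's inequality,
\begin{equation}\label{slab}
p\{|v\cdot e|>w\}\le\lambda/w^2\le\lambda^{1/5}\lesssim\rho^{-1/15},\qquad p\{|v|>\rho^{1/4}\}\lesssim\rho^{-1/2}.
\end{equation}

\smallskip\noindent\textbf{Step 2: Concentration near a point.}
Since $b_*$ is bounded, there is $c_0\in(0,1)$ such that $\{|\omega\cdot e|\ge c_0\}$ carries at least half of the measure $b_*\,d\omega$, whatever the directions of $e$ and $v-u$. Let $r_0=5w/c_0$, and let $\mathcal B$ be the set of pairs with
\[
|v\cdot e|,\ |u\cdot e|\le w,\qquad|v|,\ |u|\le\rho^{1/4},\qquad|v-u|\ge r_0 .
\]
If $(v,u)\in\mathcal B$ and $|\omega\cdot e|\ge c_0$, then $|v'\cdot e|$ and $|u'\cdot e|$ are at least $c_0r_0/2-w>w$. On $\mathcal B$ we have $\rho^{-1/2}\le|v-u|\le2\rho^{1/4}$, so $|v-u|^{-\gamma}\lesssim\rho^{3/4}$. The two conditions involving $k$ in Lemma \ref{transfer} hold because $k\ge\rho$. That lemma, with $\Phi=1$, $L=2$ and $A=\{|v\cdot e|>w\}$, gives
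\[
(p\otimes p)(\mathcal B)\lesssim\rho^{3/4}D_k(p)+\rho^{-2/15}\lesssim\rho^{-2/15}.
\]
Together with \eqref{slab}, this shows $(p\otimes p)\{|v-u|\ge r_0\}\lesssim\rho^{-1/15}$. By Fubini's theorem there is $v_0\in\R^3$ with
\begin{equation}\label{core}
a:=p\{|v-v_0|\ge r_0\}\lesssim\rho^{-1/15}.
\end{equation}
For large $\rho$ we have $a\le1/2$ and $r_0\le1/2$. Then \eqref{pbounds} gives $|v_0|\le1+\sqrt{2\Lambda}$.

\smallskip\noindent\textbf{Step 3: The particles outside the core.}
Fix $R_*\ge2(R+1+\sqrt{2\Lambda})$ so large that $4|\{|v|\le R\}|/R_*\le\eps/2$. Put $\kappa=\frac12\sin\frac1{2k_0}$. We have $|v'-u|=|v-u|\cos\frac\theta2$ and $|u'-u|=|v-u|\sin\frac\theta2$. Hence, wherever $b_*>0$,
\begin{equation}\label{angles}
2\kappa|v-u|\le|v'-u|,\ |u'-u|\le|v-u| .
\end{equation}
For $0\le i\le61$, define
\[
r_i=(2/\kappa)^ir_0,\qquad A_i=\{r_i\le|v-v_0|\le R_*+61-i\},\qquad m_i=\int_{A_i}|v-v_0|^{\bar\gamma}p(v)\,dv .
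\]
Let $|u-v_0|<r_0$, $v\in A_{i+1}$ and $b_*>0$. Then $|v-u|\ge\frac12|v-v_0|\ge r_0$. By \eqref{angles}, the distances from $v'$ and $u'$ to $v_0$ are at least $\kappa r_{i+1}-r_0\ge r_i$, and at most $|v-v_0|+2r_0$. Therefore $v',u'\in A_i$.

Apply Lemma \ref{transfer} to these triples, with $\Phi=|v-u|^{\bar\gamma}$, $A=A_i$ and $L=\rho^{1/30}$. All the velocities involved are bounded, so $K\lesssim1$. The left side is at least a constant times $m_{i+1}$, because $1-a\ge1/2$. Since $|v-u|^{\bar\gamma}\le|v-v_0|^{\bar\gamma}+|u-v_0|^{\bar\gamma}$, the integral over $A_i\times A_i$ is at most $2am_i$. By \eqref{core},
\[
m_{i+1}\lesssim\frac{D_k(p)}{\log\rho}+\rho^{-1/30}m_i .
\]
Starting from $m_0\lesssim1$ and iterating $61$ times, we obtain
\begin{equation}\label{tail}
\rho^2m_{61}\lesssim\frac{D_k(f)}{\log\rho}+\rho^{-1/30}.
\end{equation}

\smallskip\noindent\textbf{Step 4: Conclusion.}
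In $J$ we always have $|v-v_0|\le R_*$. We divide the pairs $(v,u)$ into three classes.
\begin{itemize}
\item If $|u-v_0|>R_*$, then $|u|\ge R_*/2\ge R$ and $|v-u|^{\bar\gamma}\le2|u|\le4|u|^2/R_*$. These pairs contribute at most $\eps E/2$.
\item If $v$ and $u$ are both within $r_{61}$ of $v_0$, we use $\min\{f,1\}\le1$. These pairs contribute $\lesssim\rho w^3$.
\item Otherwise, whichever of $v,u$ is farther from $v_0$ lies in $A_{61}$, and $|v-u|$ is at most twice its distance to $v_0$. We use $\min\{f,1\}\le f$. These pairs contribute at most $4\rho^2m_{61}$.
\end{itemize}
By \eqref{wcube} and \eqref{tail}, $J\le\frac\eps2E+C(1+S)/\log\rho$. This proves \eqref{Jgoal} for large $\rho$.
\end{proof}

\subsection{Compactness in velocity away from vacuum}

\begin{Lem}\label{vcomp}
Let $k\to\infty$ along a sequence of integers. Let $f_k\ge0$ satisfy $\rho(f_k)\le k$ and, for some $R\ge2$ and $\delta>0$,
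\[
\sup_k\big(E(f_k)+\Delta(f_k)+D_k(f_k)\big)<\infty,\qquad\int_{V_R}\frac{f_k}{1+f_k}\,dv\ge\delta .
\]
Then $(f_k)$ is weakly relatively compact in $L^1(\R^3)$. If moreover $f_k\rightharpoonup f$, then $\nu_f$ and $Q^+(f,f)$ are finite a.e., and
\[
\nu_{k,f_k}\to\nu_f,\qquad Q_k^+(f_k,f_k)\to Q^+(f,f)\qquad\text{locally in measure.}
\]
\end{Lem}

\begin{proof}
Fix $r>0$ such that a ball of radius $r$ has volume at most $\delta/4$.

\smallskip\noindent\textbf{(Mass)}
For $|u|\le1$ we have $\int_{V_R}\frac{f_k}{1+f_k}|v-u|^\gamma dv\ge c>0$, as is seen by discarding $\{|v-u|<r\}$. So the left side of \eqref{keyineq} is at least $c\|b\|(\rho(f_k)-E(f_k))$. Lemma \ref{key} with $\eps=1$ shows that $\rho(f_k)$ is bounded.

\smallskip\noindent\textbf{(Equi-integrability)}
For every $u$, the set
\[
U_{k,u}=\Big\{v\in V_R:f_k(v)\ge\frac{\delta}{2|V_R|},\ |v-u|\ge r\Big\}
\]
has measure at least $\delta/4$. For fixed $u$, the changes of variables $v\mapsto v'$ and $v\mapsto u'$ produce the factors $\cos^{-3}\frac\theta2$ and $\sin^{-3}\frac\theta2$ after integration in $\omega$; see \cite{ADVW}. Both are bounded where $b_*>0$. Hence
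\[
\iint b_*\,\big(f_k(v')+f_k(u')\big)\,d\omega dv\le C .
\]
By Chebyshev's inequality, there are $K$ and $c>0$, independent of $k$ and $u$, such that $f_k(v'),f_k(u')\le K$ on a subset of $U_{k,u}\times\S^2$ of $b_*\,d\omega dv$-measure at least $c$. If $f_k(u)\ge N$ and $N$ is large, the integrand $\Psi$ is at least $c'f_k(u)\log N$ on this subset. Thus, for each $R_1$ and all $k\ge k(R_1)$,
\[
\int_{\{|u|\le R_1,\ f_k\ge N\}}f_k\,du\le\frac{C(R_1)}{\log N}\,D_k(f_k).
\]
The energy bound controls $\{|u|>R_1\}$, and the Dunford--Pettis theorem gives weak compactness.

\smallskip\noindent\textbf{(Convergence)}
Let $f_k\rightharpoonup f$. Then $f_k\otimes f_k\rightharpoonup f\otimes f$ in $L^1(\R^6)$, with bounded second moments. For $0<\eta<1$, split each kernel into a far part, $|v-u|\ge\eta$, and a near part, $|v-u|<\eta$.

The far part of $\nu_{k,f_k}$ converges pointwise to that of $\nu_f$. The near parts have $L^1$ norm $O(\eta^{3+\gamma})$. This proves the assertion about $\nu$.

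The $L^1$ norm of a gain term is the integral of its kernel against $f_k\otimes f_k$. The far kernels grow at most linearly. So, with an error in $L^1$ that is arbitrarily small for large $k$, we may replace them by one regular kernel, both for $f_k$ and for $f$. For a regular kernel, $\tilde Q^+(f_k,f_k)\rightharpoonup\tilde Q^+(f,f)$. Now $\min\{f_k,N\}$ is bounded in $L^1\cap L^2$, and is uniformly close to $f_k$ in $L^1$ for large $N$. By Lemma \ref{lions} and Rellich's theorem, the convergence is strong in $L^1_{\rm loc}$. Thus the far parts of the gain terms converge in $L^1_{\rm loc}$, for every $\eta$.

By \eqref{XY}, the near part of $Q_k^+(f_k,f_k)$ is at most $Lf_k\nu_k^{\eta}+\frac2{\log L}d_k(f_k)$, where $\nu_k^\eta$ is the near part of $\nu_{k,f_k}$. Both $f_k$ and $d_k(f_k)$ are bounded in $L^1$. Choosing $L$ large and then $\eta$ small makes this bound small in measure, uniformly in $k$. By the convergence of the far parts, the same smallness holds for the part $\eta'\le|v-u|<\eta$ of $Q^+(f,f)$, uniformly in $\eta'>0$. Letting $\eta'\downarrow0$ extends it to the near part of $Q^+(f,f)$, which completes the proof.
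\end{proof}

\section{Approximate problem}\label{sec4}

For $k\ge k_0$, set
\[
\eps_k=k^{-1/2},\qquad\alpha_k=\min\{\alpha,1-1/k\},\qquad G_k=\min\{G,kM_x\}+k^{-1}M_x,
\]
\[
\chi_k[F](x)=\Big(1-\frac1k\int_{|v|\le k}F(x,v)\,dv\Big)_+ .
\]
We consider
\begin{equation}\label{approx}
v\cdot\nabla_xF+\eps_k(F-\mu)=\chi_k[F]\,Q_k(F,F),\qquad F|_{\gamma_-}=(1-\alpha_k)G_k+\alpha_kM_xj_F .
\end{equation}
The collision term depends only on $F\1_{\{|v|\le k\}}$, and it vanishes for $|v|>k$.

\subsection{Existence}

\begin{Lem}\label{exist}
Problem \eqref{approx} has a solution $F_k\ge c_ke^{-C|v|^2}$, with $c_k>0$, such that $\langle v\rangle^NF_k$ is square integrable on $\Omega\times\R^3$ and on $\gamma_\pm$ for every $N$.
\end{Lem}

\begin{proof}
In this proof, constants may depend on $k$.

\smallskip\noindent\textbf{(Linear problem)}
Let $\eps_k\le\lambda(x,v)\le C$ and $g\ge0$. We solve $v\cdot\nabla_xF+\lambda F=g$ with the boundary condition of \eqref{approx}. If the inflow is prescribed, integration along chords gives a unique solution, and
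\begin{equation}\label{L2}
\eps_k\|\langle v\rangle^NF\|_{L^2}^2+\|\langle v\rangle^NF\|_{L^2(\gamma_+)}^2\le\|\langle v\rangle^NF\|_{L^2(\gamma_-)}^2+\eps_k^{-1}\|\langle v\rangle^Ng\|_{L^2}^2 .
\end{equation}
The boundary condition becomes $j=j^0+\mathcal P(\alpha_kj)$. Here $j^0$ is the outgoing flux produced by $g$ and $(1-\alpha_k)G_k$, which is controlled in $L^2(\partial\Omega)$ by \eqref{L2} with $N=3$. The operator $\mathcal P$ is positive and is dominated by
\[
\mathcal P_0j(x)=\int_{n(x)\cdot v>0}M_{\xb}(v)\,j(\xb)\,\{n(x)\cdot v\}\,dv .
\]
The point $\xb(x,v)$ does not depend on $|v|$, and $\int_0^\infty M_y(r\omega)r^3dr=1/\pi$ for every temperature. Hence $\mathcal P_01=1$. Also $\int\mathcal P_0j\,dS=\int j\,dS$, since the chord map preserves $d\xi$. By interpolation, $\|\mathcal P\|_{L^2\to L^2}\le1$. As $\alpha_k\le1-1/k$, the Neumann series gives a unique $j\in L^2(\partial\Omega)$, and $j\ge0$. For $N\ge3$, the resulting $F$ and its traces have weighted norms at most $C_N(1+\|\langle v\rangle^Ng\|_{L^2})$.

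\smallskip\noindent\textbf{(Fixed point)}
Let $\mathcal C$ be the set of nonnegative $f\in L^2(\Omega\times\{|v|\le k\})$ with $\|f\|_{L^2}\le R_1$ and $\|v\cdot\nabla_xf\|_{L^2}\le R_2$. It is convex, and it is compact and metrizable in the weak topology. For $f\in\mathcal C$, solve the linear problem with
\[
\lambda=\eps_k+\chi_k[f]\,\nu_{k,f},\qquad g=\eps_k\mu+\chi_k[f]\,Q_k^+(f,f),
\]
and put $\mathcal Tf=F\1_{\{|v|\le k\}}$. Where $\chi_k[f]\ne0$ we have $\rho(f)\le k$, so $\lambda$ is bounded. The kernel $B_k$ is dominated by a regular kernel. Lemma \ref{lions} and $H^1\subset L^6$ therefore give
\[
\chi_k[f]\,\|Q_k^+\|_{L^2_v}\le\chi_k[f]\,\|Q_k^+\|_{L^1_v}^{2/5}\|Q_k^+\|_{L^6_v}^{3/5}\le C\|f\|_{L^2_v}^{3/5}.
\]
Thus $\|\mathcal Tf\|_{L^2}\le C(1+R_1^{3/5})$. Choosing $R_1$ and then $R_2$ large, we get $\mathcal T\mathcal C\subset\mathcal C$.

Let $f_i\rightharpoonup f$ in $\mathcal C$. By Lemma \ref{avg}, the velocity averages converge in $L^1(\Omega)$. So $\chi_k[f_i]$ and $\lambda_i$ converge boundedly in measure. For bounded $\psi$, we can write $\int Q_k^+(f_i,f_i)\psi\,dv=\iint f_i(v)f_i(u)\Xi(v,u)\,dudv$, with $\Xi$ bounded and compactly supported. Approximating $\Xi$ in $L^2$ by sums of tensor products shows that these integrals converge in measure on $\Om\!ega$.
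Hence $g_i\rightharpoonup g$ in $L^2$. Traces are weakly continuous, so every weak limit of the solutions $F_i$ solves the linear problem associated with $f$. By uniqueness, $\mathcal Tf_i\rightharpoonup\mathcal Tf$. The Schauder--Tychonoff theorem gives a fixed point.

Finally, the inflow is at least $k^{-2}M_x$, the source is at least $\eps_k\mu$, and $\lambda\le C$. The lower bound follows along each chord.
\end{proof}

\subsection{A priori estimates}
We write $f_k=F_k\1_{\{|v|\le k\}}$, $\chi_k=\chi_k[F_k]$, $j_k=j_{F_k}$, and
\[
S_k(x)=E(F_k)+\Delta(F_k)+\chi_kD_k(F_k),\qquad
I_k(x)=\int_{n(x)\cdot v>0}\frac{F_k}{M_x}\log\frac{F_k}{j_kM_x}\,d\sigma_x .
\]
The function $I_k$ is the Darroz\`es--Guiraud information. It is nonnegative by Jensen's inequality.

\begin{Lem}\label{apriori}
With $C$ independent of $k$,
\begin{gather}
\eps_k\iint(1+|v|^2)F_k\,dxdv+\int_{\gamma_+\cup\gamma_-}(1+|v|^2)F_k\,d\xi\le C,\label{ap1}\\
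\int_\Omega S_k\,dx+\int_{\partial\Omega}I_k\,dS+\int_{\Gamma_o}j_k\log^+j_k\,dS\le C.\label{ap2}
\end{gather}
Moreover, $\eps_k\iint F_k\,dxdv\to0$ and $\chi_k\to1$ in $L^1(\Omega)$.
\end{Lem}

\begin{proof}
Lemma \ref{exist} justifies all the uses of Green's formula below. By (H1), the fluxes of mass, energy and entropy of $G_k$ are uniformly bounded.

\smallskip\noindent\textbf{(Mass, energy and wall flux)}
Integrating \eqref{approx} gives
\begin{equation}\label{massk}
\eps_k\iint F_k+\int_{\partial\Omega}(1-\alpha_k)j_k\,dS=\eps_k|\Omega|+\int_{\gamma_-}(1-\alpha_k)G_k\,d\xi\le C .
\end{equation}
So the incoming and outgoing mass fluxes through $\Gamma_o$ are bounded. Put $W=\int_{\Gamma_w}j_k\,dS$. The multiplier $|v|^2$ gives
\begin{equation}\label{energyk}
\eps_k\iint|v|^2F_k+\int_{\gamma_+}|v|^2F_k\,d\xi=3\eps_k|\Omega|+\int_{\gamma_-}|v|^2F_k\,d\xi\le C(1+W).
\end{equation}
The multiplier $v\cdot\nabla\phi$ gives
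\begin{equation}\label{virial}
\int_{\partial\Omega}\int_{\R^3}(v\cdot\nabla\phi)(n\cdot v)F_k\,dvdS=\iint(v\cdot\nabla^2\phi\,v)F_k-\eps_k\iint(v\cdot\nabla\phi)F_k .
\end{equation}
On $\Gamma_w$ the integrand on the left is $-(n\cdot v)^2F_k$, and $F_k\ge\frac12M_xj_k$ for incoming $v$. Since $\nabla^2\phi\ge0$,
\[
cW\le C\int_{\Gamma_o\times\R^3}|v|F_k\,d\xi+C\eps_k\iint|v|F_k\le C(1+W)^{1/2},
\]
by the Cauchy--Schwarz inequality, \eqref{massk} and \eqref{energyk}. Hence $W\le C$, and \eqref{ap1} follows. In particular, $\int_\Omega(1-\chi_k)\,dx\le k^{-1}\iint F_k\le Ck^{-1/2}$.

\smallskip\noindent\textbf{(Momentum flux)}
Identity \eqref{virial}, with $|x|^2/2$ in place of $\phi$, now bounds $\int_\Omega E(F_k)\,dx$. By conservation of momentum, the tensor $P(F_k)\1_\Omega$ satisfies
\[
\|\operatorname{Div}(P(F_k)\1_\Omega)\|_{\mathcal M}\le\int_{\gamma_+\cup\gamma_-}|v|F_k\,d\xi+\eps_k\iint|v|F_k\le C .
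\]
Lemma \ref{serre} bounds $\int_\Omega\Delta(F_k)\,dx$.

\smallskip\noindent\textbf{(Entropy)}
The multiplier $\log(F_k/\mu)$ gives
\begin{equation}\label{Hk}
\Big(\int_{\gamma_+}-\int_{\gamma_-}\Big)h(F_k/\mu)\,\mu\,d\xi+\int_\Omega\chi_kD_k(F_k)\,dx+\eps_k\iint(F_k-\mu)\log\frac{F_k}\mu=0 .
\end{equation}
By \eqref{ap1}, replacing $h(F_k/\mu)\mu$ by $F_k\log(F_k/M_x)$ changes the boundary terms by a bounded amount. Let $\zeta(s)=s\log s$. For a.e.\ $x\in\partial\Omega$,
\begin{align*}
\int_{n\cdot v>0}\zeta(F_k/M_x)\,d\sigma_x&=I_k+\zeta(j_k),\\
\int_{n\cdot v<0}\zeta(F_k/M_x)\,d\sigma_x&\le\alpha_k\zeta(j_k)+(1-\alpha_k)\int_{n\cdot v<0}\zeta(G_k/M_x)\,d\sigma_x ,
\end{align*}
the second line by convexity. Therefore
\[
\int_{\partial\Omega}\big(I_k+(1-\alpha_k)\zeta(j_k)\big)\,dS+\int_\Omega\chi_kD_k(F_k)\,dx+\eps_k\iint(F_k-\mu)\log\frac{F_k}\mu\le C .
\]
Since $\zeta\ge-1$, this completes the proof of \eqref{ap2}.

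For $N\ge2$, the last integrand is at least $\frac12F_k\log N$ on $\{F_k\ge N\}$. The energy bound gives $\iint_{\{F_k<N\}}F_k\le CN$. Hence $\eps_k\iint F_k\le CN\eps_k+C/\log N$. Let $k\to\infty$ and then $N\to\infty$.
\end{proof}

\section{Large data problem}\label{sec5}

We now let $k\to\infty$, and we pass to subsequences without relabeling. We may assume that $\chi_k\to1$ a.e. Put
\[
q_k^\pm=\chi_kQ_k^\pm(F_k,F_k),\qquad\nu_k=\chi_k\,\nu_{k,F_k},
\]
so that $q_k^-=\nu_kF_k$.

\subsection{Convergence of the collision terms}

\begin{Lem}\label{equi}
For each $R$, the sequences $q_k^\pm/(1+F_k)$ are equi-integrable on $\Omega\times V_R$.
\end{Lem}

\begin{proof}
Let $\eps>0$, and take $\rho_0$ from Lemma \ref{key}. Where $\chi_k\neq0$ we have $\rho(f_k)\le k$. Multiplying \eqref{keyineq} for $f_k$ by $\chi_k\le1$ and using \eqref{ap2}, we get
\[
\int_{\{\rho(f_k)\ge\rho_0\}}\int_{V_R}\frac{q_k^-}{1+F_k}\,dvdx\le\eps\int_\Omega(1+S_k)\,dx\le C\eps .
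\]
On the rest of $\Omega$ we use $q_k^-/(1+F_k)\le\nu_{f_k}$. Fix $r\in(1,2]$ with $r\gamma>-3$. Minkowski's inequality gives $\|\nu_{f_k}\|_{L^r(V_R)}\le C_R(\rho_0+\sqrt{\rho_0E(f_k)})$ there, and this is bounded in $L^2(\Omega)$. So $q_k^-/(1+F_k)$ is the sum of a term of norm $O(\eps)$ in $L^1$ and a term bounded in $L^r$. It is therefore equi-integrable. The statement for $q_k^+$ follows from \eqref{gainloss} and \eqref{ap2}, since $L$ is arbitrary.
\end{proof}

\begin{Lem}\label{coeff}
There are a function $F\ge0$, with $F(x,\cdot)\in L^1(\R^3)$ for a.e.\ $x$, and a measurable partition $\Omega=\Omega_0\cup\Omega_+$ such that, along a subsequence:
\begin{enumerate}
\item $F=0$ and $F_k\to0$ a.e.\ on $\Omega_0\times\R^3$;
\item $\nu_k\to\nu_F<\infty$ and $q_k^+\to Q^+(F,F)<\infty$ a.e.\ on $\Omega_+\times\R^3$;
\item if a further subsequence of $(F_k)$ converges a.e., then its limit is $F$.
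\end{enumerate}
\end{Lem}

\begin{proof}
For integers $N\ge1$, let $\beta_N(s)=s/(1+s/N)$. Then $\beta_N'(s)\le N/(1+s)$. By Lemma \ref{equi}, the functions $\beta_N(F_k)$ satisfy the hypotheses of Lemma \ref{avg} on each $\Omega\times V_R$. A diagonal argument, using a countable dense set of test functions, gives $g_N$ such that
\begin{equation}\label{weakx}
\beta_N(F_k)(x,\cdot)\overset{*}{\rightharpoonup}g_N(x,\cdot)\quad\text{in }L^\infty(\R^3),\qquad\text{for a.e.\ $x$ and all $N$.}
\end{equation}
The sequence $g_N$ is nondecreasing, and we define $F=\lim_Ng_N$. Assertion (3) follows at once.

Let $\Omega_0=\{x:g_1(x,\cdot)=0\text{ a.e.}\}$. There the nonnegative functions $\beta_1(F_k)$ tend to zero weakly, hence in $L^1_{\rm loc}$. Since $\beta_N\le N\beta_1$, we also have $F=0$ there. This gives (1) along a subsequence.

Now fix $x\in\Omega_+$ at which \eqref{weakx} holds and $\chi_k(x)\to1$. Consider any subsequence on which $S_k(x)$ is bounded. For large $k$, the functions $f_k(x,\cdot)$ satisfy the hypotheses of Lemma \ref{vcomp}, with $R$ and $\delta$ depending on $x$. They are thus weakly relatively compact, and $\sup_k\|f_k-\beta_N(f_k)\|_{L^1_v}\to0$ as $N\to\infty$. By \eqref{weakx}, their only weak limit point is $F(x,\cdot)$. In particular $F(x,\cdot)\in L^1$; this holds for a.e.\ $x\in\Omega_+$, because $\liminf S_k<\infty$ a.e.\ by Fatou's lemma. Moreover, Lemma \ref{vcomp} shows that
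\[
Z_k(x)=\int_{\R^3}\min\big\{1,\ |\nu_k-\nu_F|+|q_k^+-Q^+(F,F)|\big\}\,\mu\,dv\to0
\]
along the subsequence. By Lemma \ref{select}, $Z_k\to0$ in measure on $\Omega_+$. A further extraction gives (2).
\end{proof}

\subsection{Convergence along characteristics}
Define $q=Q^+(F,F)$ on $\Omega\times\R^3$, and
\[
\nu=\nu_F\ \text{ on }\Omega_+\times\R^3,\qquad\nu=+\infty\ \text{ on }\Omega_0\times\R^3 .
\]
On the chord of $z\in\gamma_-$, we regard all functions as functions of $s\in[0,\tf]$. With the convention $e^{-\infty}=0$, set
\[
\mathsf a(z,s)=e^{-\int_0^s\nu},\qquad\mathsf c(z,s)=\int_0^se^{-\int_r^s\nu}\,q(r)\,dr .
\]
We do not assume that $\nu$ is integrable on chords.

\begin{Lem}\label{affine}
For each $R$, the functions
\[
Y_k(z)=\sup_{0\le s\le\tf}\big|F_k(x+sv,v)-\mathsf a(z,s)F_k(z)-\mathsf c(z,s)\big|,\qquad z=(x,v),
\]
tend to zero in measure on $\gamma_-\cap\{v\in V_R\}$.
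\end{Lem}

\begin{proof}
By Lemma \ref{equi} and the de la Vall\'ee-Poussin criterion, together with \eqref{chord} and \eqref{ap1}, there is a superlinear function $\Theta\ge0$ such that
\[
\tilde S_k(z)=F_k(z)+\int_0^{\tf}\Theta\Big(\frac{q_k^++q_k^-}{1+F_k}\Big)\,ds
\]
is bounded in $L^1(\gamma_-\cap\{v\in V_R\})$. On almost every chord, the convergences (1) and (2) of Lemma \ref{coeff} hold for a.e.\ $s$. Fix such a chord, and a subsequence on which $\tilde S_k(z)$ is bounded. By Lemma \ref{select}, it suffices to find a further subsequence on which $Y_k(z)\to0$.

On the chord,
\begin{equation}\label{logk}
\frac d{ds}\log(1+F_k)=\frac{q_k^+-q_k^-+\eps_k(\mu-F_k)}{1+F_k}.
\end{equation}
These derivatives are equi-integrable, and the initial values are bounded. So, along a further subsequence, $F_k$ converges uniformly to an absolutely continuous function $y\ge0$, and the derivatives converge weakly in $L^1$. On the part of the chord over $\Omega_0$, we have $y=0$ a.e. On the part over $\Omega_+$, Vitali's theorem shows that $q$ and $\nu y$ are integrable and that $y'=q-\nu y$. It remains to prove that
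\begin{equation}\label{duh}
y(s)=\mathsf a(z,s)\,y(0)+\mathsf c(z,s)\qquad\text{for all }s .
\end{equation}

Fix $s$, and let $s_*=\inf\{r\in[0,s]:\int_r^s\nu<\infty\}$. For $s_*<r\le s$, almost all of $[r,s]$ lies over $\Omega_+$, and $\nu$ is integrable on it. We solve the linear equation on $[r,s]$ and let $r\downarrow s_*$. This gives
\begin{equation}\label{duh2}
y(s)=e^{-\int_{s_*}^s\nu}\,y(s_*)+\int_{s_*}^se^{-\int_r^s\nu}\,q(r)\,dr,
\end{equation}
which is trivially true also if $s_*=s$. If $s_*=0$, this is \eqref{duh}.

Suppose that $s_*>0$. Then $\mathsf a(z,s)=0$, and the integral in \eqref{duh2} equals $\mathsf c(z,s)$. We must show that the first term in \eqref{duh2} vanishes. This is clear if $\int_{s_*}^s\nu=\infty$. Otherwise $\int_r^{s_*}\nu=\infty$ for every $r<s_*$. If $y(s_*)$ were positive, then $y$ would be bounded below near $s_*$. Almost every nearby point would lie over $\Omega_+$, and the integrability of $\nu y$ would make $\nu$ integrable near $s_*$, a contradiction. Hence $y(s_*)=0$, and \eqref{duh} follows.
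\end{proof}

\subsection{Convergence of the boundary flux}
For integers $N\ge2$, define
\[
j_k^N(x)=\int_{n(x)\cdot v>0}\min\{F_k/M_x,N\}\,d\sigma_x .
\]
Since $s\log^+s\le\zeta(s)+1$,
\begin{equation}\label{jN}
0\le j_k-j_k^N\le\frac{I_k+\zeta(j_k)+1}{\log N}.
\end{equation}
Both $I_k$ and $j_k$ are bounded in $L^1(\partial\Omega)$. So the right side tends to zero in measure as $N\to\infty$, uniformly in $k$.

\begin{Lem}\label{flux}
A subsequence of $(j_k)$ converges in measure on $\partial\Omega$.
\end{Lem}

\begin{proof}
By \eqref{jN}, it suffices to find a subsequence along which each $j_k^N$ converges in measure. Use Lemma \ref{affine} at $s=\tf$, together with the boundary condition in \eqref{approx}. We have $G_k\to G$ a.e.\ and $(\alpha_k-\alpha)j_k\to0$ in $L^1$. Hence there are measurable $\mathsf a_1,\mathsf c_1\ge0$ on $\gamma_+$, finite a.e.\ and independent of $k$, such that
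\[
\frac{F_k(x,v)}{M_x(v)}-\mathsf a_1(x,v)\,j_k(\xb(x,v))-\mathsf c_1(x,v)\to0\qquad\text{locally in measure on }\gamma_+ .
\]
By dominated convergence, $j_k^N-\tilde\jmath_k^N\to0$ in $L^1(\partial\Omega)$, where
\[
\tilde\jmath_k^N(x)=\int_{n(x)\cdot v>0}\min\big\{\mathsf a_1\,j_k(\xb)+\mathsf c_1,\ N\big\}\,d\sigma_x .
\]

Since $(j_k)$ is bounded in $L^1$, a subsequence generates a Young measure $(\pi_y)_{y\in\partial\Omega}$ made of probability measures on $[0,\infty)$. Fix $x\in\partial\Omega$ outside a null set. The radial projection from $x$ is locally Lipschitz on $\R^3\setminus\{x\}$, so it sends $dS$-null subsets of $\partial\Omega$ to null subsets of $\S^2$. Consequently the map $v\mapsto\xb(x,v)$ pushes every integrable density in $v$ forward to an integrable density on $\partial\Omega$. Composition with this map therefore preserves weak-$*$ convergence in $L^\infty$, and $j_k(\xb(x,\cdot))$ generates the Young measure $\pi_{\xb(x,\cdot)}$.

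The integrand in $\tilde\jmath_k^N(x)$ is bounded, measurable in $v$, and continuous in the value of $j_k(\xb)$. Hence $\tilde\jmath_k^N(x)$ converges, for a.e.\ $x$ and every $N$.
\end{proof}

\subsection{Proof of the main theorem}

\begin{proof}[\textbf{Proof of Theorem \ref{thm2}}]
By Lemmas \ref{affine} and \ref{flux}, we may assume that $Y_k\to0$ a.e.\ on $\gamma_-$ and that $j_k\to j$ a.e.\ on $\partial\Omega$. Fatou's lemma gives $j\in L^1(\partial\Omega)$. Then $F_k\to(1-\alpha)G+\alpha M_xj$ a.e.\ on $\gamma_-$. Since $\mathsf a\le1$, the functions $F_k$ converge uniformly on almost every chord, endpoints included. By \eqref{chord} and Lemma \ref{coeff}(3), the limit is $F$. Thus $F_k\to F$ a.e.\ in $\Omega\times\R^3$, and the traces converge a.e.\ to those of $F$.

\smallskip\noindent\textbf{(Bounds)}
The bounds for $E(F)$, $D(F)$ and the traces in \eqref{bounds} follow from Lemma \ref{apriori} and Fatou's lemma. For $\Delta(F)$, pass to the limit first in $\Delta(\min\{F_k,N\}\1_{\{|v|\le N\}})\le\Delta(F_k)$, and then let $N\to\infty$. Together with Lemma \ref{coeff}, this also gives part (1) of Definition \ref{def}.

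\smallskip\noindent\textbf{(Equation)}
We have $\log(1+F_k)\le\log(1+|v|^{-2})+(|v|^2F_k)^{1/2}$. So $\log(1+F_k)$ is bounded in $L^2(\Omega\times V_R)$, and it converges to $\log(1+F)$ in $L^1(\Omega\times V_R)$. By \eqref{logk} and Lemma \ref{equi}, $v\cdot\nabla_x\log(1+F_k)$ converges weakly in $L^1(\Omega\times V_R)$ to $v\cdot\nabla_x\log(1+F)$.

On $\Omega_+\times V_R$, Lemmas \ref{equi} and \ref{coeff} and Vitali's theorem give
\[
\frac{q_k^\pm}{1+F_k}\to\frac{Q^\pm(F,F)}{1+F}\qquad\text{in }L^1 .
\]
On $\Omega_0\times V_R$ we have $F=0$ and $Q^\pm(F,F)=0$. There $v\cdot\nabla_x\log(1+F)=0$ a.e.\ as well, because the derivative of an absolutely continuous function vanishes a.e.\ on its zero set. This proves part (2) of Definition \ref{def}.

\smallskip\noindent\textbf{(Boundary condition)}
By dominated convergence, $j_k^N\to\int_{n\cdot v>0}\min\{F/M_x,N\}\,d\sigma_x$ a.e. Letting $N\to\infty$ and using \eqref{jN}, we find $j=j_F$. Hence \eqref{BC} holds, and $F$ is a renormalized solution.

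\smallskip\noindent\textbf{(Mass balance)}
On $\Gamma_o$, the sequence $j_k$ is equi-integrable by \eqref{ap2}, so it converges in $L^1$. On $\Gamma_w$, we have $(1-\alpha_k)j_k=j_k/k\to0$ in $L^1$. Also $\eps_k\iint F_k\to0$. The limit of \eqref{massk} is therefore
\[
\int_{\partial\Omega}(1-\alpha)j_F\,dS=\int_{\gamma_-}(1-\alpha)G\,d\xi ,
\]
which is \eqref{mass} in view of \eqref{BC}.

\smallskip\noindent\textbf{(Entropy inequality)}
If $T_w\equiv1$, then $M_x=\sqrt{2\pi}\,\mu$. The convexity of $h$ and Jensen's inequality give
\[
\int_{\gamma_-}h(F_k/\mu)\,\mu\,d\xi\le\int_{\gamma_-}(1-\alpha_k)\,h(G_k/\mu)\,\mu\,d\xi+\int_{\gamma_+}\alpha_k\,h(F_k/\mu)\,\mu\,d\xi .
\]
Since $h\ge0$, identity \eqref{Hk} yields
\[
\int_\Omega\chi_kD_k(F_k)\,dx\le\int_{\gamma_-}(1-\alpha_k)\,h(G_k/\mu)\,\mu\,d\xi .
\]
We obtain \eqref{entropy} by Fatou's lemma on the left, and by (H1) and dominated convergence on the right.
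\end{proof}

\end{document}
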